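\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\par\vspace{0.3cm}\noindent{\bf #1}}
\newcommand{\pf}{\par\vspace{0.15cm}\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\par\vspace{0.25cm}}

\begin{document}
\title{On approximation by conjugacy in dimension 1:\\ entropy and resilient orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A change of coordinates makes any action of a countable group on the circle or the interval bi-Lipschitz \cite{DKN,De}. Navas \cite{Na14} showed that small groups allow much more. For finitely generated groups of subexponential growth, the Lipschitz constants of the generators can be made arbitrarily close to $1$. For $C^1$ actions of finitely generated nilpotent groups, the conjugates can be kept $C^1$, and they converge to translations along a continuous path. This Note removes the algebraic hypotheses by addressing three questions:

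\vspace{0.1cm}
\noindent{\em -- Exactly which actions have conjugates arbitrarily close to translations?}

\noindent{\em -- For the other actions, what is the best Lipschitz constant?}

\noindent{\em -- Can the conjugacies be chosen to depend continuously on the action?}
\vspace{0.1cm}

Throughout, $X$ is $[0,1]$ or $\mathbb R/\mathbb Z$, the group $\Gamma$ is countable, actions preserve orientation, and conjugacies are topological. A {\em system} is a finite symmetric set $S\subset\Gamma$ containing the identity. We write $h(S)$ for the geometric entropy, in the sense of Ghys, Langevin and Walczak \cite{GLW}, of the action of $\langle S\rangle$ with respect to $S$. It is a conjugacy invariant, and its definition is recalled in \S I.

\head{Theorem A.} For an action by $C^1$ diffeomorphisms of $X$ and any system $S$, the infimum over all conjugates of $\max_{g\in S}\mathrm{Lip}(g)$ equals $e^{h(S)}$. This equality fails for some actions by bi-Lipschitz homeomorphisms.
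\vspace{0.3cm}

The corresponding problem for a single interval map was studied by Bobok and Roth \cite{BR}. When the entropy vanishes, no regularity is needed, and the conjugates can even be made differentiable. To state this, recall that an action has a {\em resilient orbit} if there are an interval $[x,y]$ and elements $f,g$ with
\begin{equation}\label{res}
x<f(x)<f(y)<g(x)<g(y)<y.
\end{equation}
We say that a point $x$ is {\em slow} if $|S^nx|$ grows subexponentially for every system $S$.

\head{Theorem B.} For an action of $\Gamma$ by homeomorphisms of $X$, the following are equivalent:

\noindent (i) $h(S)=0$ for every system $S$;

\noindent (ii) for all $S$ and $\eps>0$, there is a conjugate action with $\mathrm{Lip}(g)\le e^\eps$ for $g\in S$;

\noindent (iii) for all $S$ and $\eps>0$, there is a conjugate action by $C^1$ diffeomorphisms with $|\log Dg|\le\eps$ for $g\in S$;

\noindent (iv) the action has no resilient orbit and is conjugate to a $C^1$ action.

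\noindent These conditions hold whenever the slow points are dense. In particular, they hold for every action of a group whose finitely generated subgroups have subexponential growth.
\vspace{0.3cm}

The implication (iv)$\Rightarrow$(iii) answers the Question of \cite{Na14} in its strong, $C^1$ form (see also \cite[Question 24]{Na18} and \cite[Remark 3.2]{KMST}). The implication (iv)$\Rightarrow$(i) is due to Hurder \cite{Hu}; we do not use his theorem, and obtain it along the way. The converse seems to be new: {\em among actions without resilient orbits, entropy is the only obstruction to $C^1$ smoothing.}

The closest earlier result on smoothing is that of Kim, Matte Bon, de la Salle and Triestino \cite{KMST}. They proved that if all points are slow, then some {\em blow-up} of the action is $C^1$ and close to rotations. They left open whether actions of groups of subexponential growth are {\em conjugate} to $C^1$ actions, which Parkhe \cite{Pa} had shown for finitely generated virtually nilpotent groups. Theorem B settles this. The entropy of one-dimensional actions is also the subject of work in progress by Navas, Rivas and Triestino \cite{Ri}, with which parts of this Note may overlap.

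We next let the action vary. Denote by $\mathcal R$ the space of $C^1$ actions of $\Gamma$ on $X$ without resilient orbits, with the topology of $C^1$ convergence of each element. Since the elements in (\ref{res}) generate a free semigroup, $\mathcal R$ is the space of {\em all} $C^1$ actions if $\Gamma$ has no free subsemigroup on two generators.

\head{Theorem C.} There is a continuous family of absolutely continuous homeomorphisms $\psi_{\rho,t}$, where $(\rho,t)\in\mathcal R\times[0,\infty)$, such that $\psi_{\rho,0}=id$ and $\rho_t:=\psi_{\rho,t}\,\rho\,\psi_{\rho,t}^{-1}$ defines a continuous map $\mathcal R\times[0,\infty]\to\mathcal R$. Here $\rho_\infty$ is the trivial action in the case of the interval, and the action by the rotation numbers of $\rho$ in the case of the circle. Consequently, $\mathcal R$ is contractible for the interval, and homotopy equivalent to $\mathrm{Hom}(\Gamma,\mathbb R/\mathbb Z)$ for the circle.
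\vspace{0.3cm}

For nilpotent groups, this upgrades the path-connectedness of \cite[Th\'eor\`eme C]{Na14} to a description of the homotopy type. It also covers the Grigorchuk--Mach\`{\i} group, proposed there as a test case. Resilient orbits cannot simply be allowed, since the space of $C^1$ actions of Thompson's group $F$ is disconnected (see \cite{EN}).

Finally, Navas pointed out that the natural setting for his question is that of pseudogroups. Call {\em piece} the restriction of an element of a pseudogroup to a compact interval in its domain. The next statement applies to the holonomy of transversely oriented $C^1$ foliations of codimension $1$ on compact manifolds.

\head{Theorem D.} Let $\mathcal G$ be a countably generated pseudogroup of increasing $C^1$ local diffeomorphisms of a bounded open set $T\subset\mathbb R$. Then $\mathcal G$ has no resilient orbit if and only if, for every finite set of pieces and every $\eps>0$, it is conjugate to a $C^1$ pseudogroup in which these pieces satisfy $|\log Dg|\le\eps$.
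\vspace{0.3cm}

The proofs rest on a notion of growth for measures (\S I). A measure of subexponential growth can be corrected so that its Radon--Nikodym derivatives become continuous and close to $1$ (\S II). For $C^1$ actions without resilient orbits, Lebesgue measure is such a measure (\S III). For continuous actions of zero entropy, we construct one (\S IV).

\head{I. On entropy and the growth of measures.}
Let $p_S(n,\delta)$ be the largest number of intervals with disjoint interiors, each of which is sent by some element of $S^n$ onto an interval of length $\ge\delta$. Then
$$h(S)=\sup_{\delta>0}\ \limsup_{n\to\infty}\frac1n\log p_S(n,\delta).$$
Indeed, \cite{GLW} uses the same formula with the largest cardinality $s$ of a {\em separated} set, that is, a set any two points of which are sent at distance $\ge\delta$ by an element of $S^n$. Consecutive points of such a set give $p_S\ge s-1$. Conversely, let $\delta$ be so small that $S$ sends intervals of length $\le\delta$ to intervals of length $\le1/2$. Then the left endpoints of $p_S$ intervals as above are separated: the shortest interval joining two of them contains one of the $p_S$ intervals, and we may stop the corresponding word as soon as the length reaches $\delta$.

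If $S$ acts by $e^a$-Lipschitz maps, then $p_S(n,\delta)\le e^{an}/\delta$, so $h(S)\le a$. We will also use the following {\em ping-pong remark}. If $f(J)$ and $g(J)$ are disjoint subintervals of a compact interval $J$, then $fg$ and $gf$ produce a resilient orbit. Moreover, positive words of length $n$ in $f,g$ give $2^n$ disjoint images of $J$, so the entropy is positive.

For a finite Borel measure $m$ on $X$, let
$$M_S^n(m):=\bigvee_{g\in S^n}g_*m$$
be the least measure dominating all these images, and let $V_S^n(m)$ be its total mass. Thus $V_S^n(\delta_x)=|S^nx|$, and for a $C^1$ action $V_S^n(\Leb)=\int\max_{g\in S^n}Dg$. The functional $V_S^n$ is monotone, homogeneous and countably subadditive. It is also lower semicontinuous for weak convergence, being the supremum of $\sum_g\int\varphi_g\circ g\,dm$ over continuous partitions of unity $(\varphi_g)_{g\in S^n}$. We call $m$ {\em tempered} if $V_S^n(m)$ grows subexponentially for every system $S$.

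The following is a variant of Deroin's construction used in \cite[\S I]{Na14}, with suprema in place of sums over the group. For $a>0$, put
\begin{equation}\label{nu}
\nu:=\sum_{n\ge0}e^{-an}M_S^n(m).
\end{equation}
This measure is finite if $a$ exceeds the exponential growth rate of $V_S^n(m)$. Since $g_*M_S^n\le M_S^{n+1}$ for $g\in S$, it satisfies
\begin{equation}\label{quasi}
m\le\nu,\qquad g_*\nu\le e^a\nu\quad(g\in S).
\end{equation}

A finite measure $\mu$ with full support and no atoms gives a homeomorphism $\psi(x):=\mu([0,x])/\mu(X)$. If $g_*\mu\le e^a\mu$ for all $g\in S$, then the maps $\psi g\psi^{-1}$, $g\in S$, are $e^a$-Lipschitz. If there is a continuous function $c(g)$ with
\begin{equation}\label{RN}
\mu(gA)=\int_Ae^{c(g)}\,d\mu\qquad\mbox{for all Borel sets }A,
\end{equation}
then $\psi g\psi^{-1}$ is a $C^1$ diffeomorphism with derivative $e^{c(g)}\circ\psi^{-1}$.

\head{Proof of the equality in Theorem A.} We have seen that the infimum is at least $e^{h(S)}$. Given $\eps>0$, choose $\delta$ so that $\log Dg$, for $g\in S$, varies by at most $\eps$ on intervals of length $\delta$. Cut $X$ into consecutive intervals $J$ with $\max_{g\in S^n}|gJ|=\delta$, allowing $\le\delta$ for the last one. There are at most $p_S(n,\delta)+1$ of them. For $g\in S^n$, the function $\log Dg$ varies by at most $\eps n$ on $J$, so $Dg\le e^{\eps n}\delta/|J|$ there. Hence
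$$V_S^n(\Leb)\le e^{\eps n}\delta\,\big(p_S(n,\delta)+1\big).$$
For $m=\Leb$ and any $a>h(S)$, the measure (\ref{nu}) is therefore finite, and it gives an $e^a$-Lipschitz conjugate.\eop

The counterexample announced in Theorem A is given in \S VII.

\head{II. Continuous derivatives via approximation of densities.}
The Radon--Nikodym derivatives of (\ref{nu}) are in general only measurable. We correct this by a successive approximation, in the spirit of Ko\v cergin's theorem that integrable functions are cohomologous to continuous ones \cite{Ko}. The argument works on any compact metric space.

\head{Lemma (on continuous derivatives).} {\em Let $m$ be tempered, $S$ a system and $\eps>0$. There is a finite measure $\mu$ satisfying (\ref{RN}) for every $g\in\Gamma$, with $c(g)$ continuous, and with $|c(g)|\le\eps$ for $g\in S$. Moreover, $m\ll\mu$, and $\mu$ vanishes on every set that is null for all the measures $g_*m$.}

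\pf Choose systems $S=S_0\subset S_1\subset\cdots$ exhausting $\Gamma$, and put $\eps_k:=2^{-k-2}\eps$. Let $\nu_k$ be the measure (\ref{nu}) for $S_k$ and $a=\eps_k$. Then $m\le\nu_0\le\nu_1\le\cdots$, so we may write
$$\nu_k=q_k\,\nu_{k+1},\qquad 0\le q_k\le1.$$
Call a function $u$ {\em $k$-moderate} if $u\circ g\le e^{2\eps_k}u$ for all $g\in S_k$. By (\ref{quasi}), $q_k$ satisfies this $\nu_{k+1}$-almost everywhere. For $\varphi:X\to[0,1]$, set
\begin{equation}\label{hat}
\widehat\varphi:=\sup_{n\ge0}\ e^{-2\eps_kn}\max_{g\in S_k^n}\varphi\circ g.
\end{equation}
This function is $k$-moderate, and $\varphi\le\widehat\varphi\le1$. Discarding the terms with $n>N$ changes it by at most $e^{-2\eps_kN}$, so it is continuous if $\varphi$ is. Also $\widehat q_k=q_k$ almost everywhere.

Take continuous functions $\varphi_j:X\to(0,1]$ converging to $q_k$ almost everywhere for $\nu_{k+1}$. As $S_k$ preserves the null sets of $\nu_{k+1}$, the functions $\widehat\varphi_j$ also converge to $q_k$ almost everywhere. We thus obtain a continuous $k$-moderate function $u_k:X\to(0,1]$ with
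\begin{equation}\label{tol}
\int|u_k-q_k|\,d\nu_{k+1}<2^{-k}.
\end{equation}

Let $\mu_k:=u_0\cdots u_{k-1}\,\nu_k$. Since $\mu_{k+1}-\mu_k=u_0\cdots u_{k-1}(u_k-q_k)\,\nu_{k+1}$, these measures converge in total variation to a measure $\mu$. It vanishes on the sets that are null for all the $g_*m$.

For $g\in S_k$, the measure $\mu_k$ satisfies (\ref{RN}) with a measurable exponent that differs by at most $\eps_k$ from the $k$-th partial sum of
\begin{equation}\label{series}
c(g):=\sum_{j\ge0}\big(\log u_j\circ g-\log u_j\big).
\end{equation}
The terms of this series are continuous, and the $j$-th one is bounded by $2\eps_j$ as soon as $g\in S_j$. So the series converges uniformly, (\ref{RN}) passes to the limit, and $|c(g)|\le\sum2\eps_j=\eps$ for $g\in S$.

It remains to see that $m\ll\mu$. We have $q_k>0$ almost everywhere for $\nu_k$, and (\ref{tol}) gives $\int|u_k/q_k-1|\,d\nu_k<2^{-k}$. Since $\nu_0\le\nu_k$, the product $\prod u_k/q_k$ converges $\nu_0$-almost everywhere to a positive function. Now $\mu_k\ge\big(\prod_{j<k}u_j/q_j\big)\nu_0$, and Fatou's lemma yields $\nu_0\ll\mu$.\eop

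In particular, {\em a tempered measure with full support and no atoms gives condition (iii) of Theorem B}. This already answers the question of \cite{KMST}, because $V_S^n(\Leb)\le|S^n|$ for every action by homeomorphisms.

\head{III. On $C^1$ actions without resilient orbits.}
We now show that Lebesgue measure is tempered for these actions. The uniformity in the statement will be needed for Theorem C.

\head{Proposition (on the growth of Lebesgue measure).} {\em For a $C^1$ action without resilient orbits, a system $S$ and $\eps>0$, we have $V_S^n(\Leb)\le Ce^{4\eps n}$ for all $n$. The constant $C$ depends only on $\eps$, and on a bound and a modulus of continuity for the functions $\log Dg$, $g\in S$.}
\vspace{0.25cm}

As in \cite{Hu,HL}, we use Pliss times \cite{Pl} to produce hyperbolic fixed points. We will see that a large derivative can only occur very close to the orbits of finitely many of these points, and that those orbits grow slowly.

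Let $\omega$ be the modulus of continuity, and take $L$ with $|\log Dg|\le L-3\eps$ for $g\in S$. Choose $r\le1/4$ with $\omega(r)\le\eps$. We denote by $B(x,r)$ the closed ball in $X$. Let $F$ be the set of points $z$ fixed by some $f\in\Gamma$ that satisfies $Df\le1/4$ on $B(z,r/2)$. The ping-pong remark has two consequences.

\vspace{0.1cm}
\noindent -- Distinct points of $F$ are at distance $>r/4$. Otherwise, the two contractions would send the interval joining them to disjoint subintervals. Hence $|F|\le N:=1+\lceil4/r\rceil$.

\noindent -- The orbit of $z\in F$ meets $B(z,r/4)$ only at $z$. Otherwise, some $g(z)$ would be interior to a compact interval $J\subset B(z,r/2)$ with endpoint $z$. Then $f^k(J)$ and $gf^k(J)$ would be disjoint subintervals of $J$ for large $k$.
\vspace{0.1cm}

For $z,z'\in F$, write $z'\prec z$ if $z'$ is an accumulation point of the orbit of $z$. The accumulation points of an orbit form a closed invariant set, so $\prec$ is transitive. By the second property, it is a strict partial order.

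For $Z\subset F$ and $n\ge0$, consider the $1$-Lipschitz function
$$d_{n,Z}(y):=\max\Big\{e^{-Ln},\ \min\Big(e^{-3\eps n},\ \min_{0\le i\le n}e^{-3\eps i}\,\dist(y,S^{n-i}Z)\Big)\Big\},$$
where $\dist(y,\emptyset)=\infty$. It decreases when $Z$ increases. As $\int_{-1}^1\min(e^{Ln},1/|t|)\,dt=2(1+Ln)$, we have
\begin{equation}\label{int}
\int_X\frac{dy}{d_{n,Z}(y)}\le e^{3\eps n}+2(1+Ln)\sum_{i=0}^ne^{3\eps i}\,|S^{n-i}Z|.
\end{equation}
Fix $\sigma>0$. In the rest of this section, $C\ge1$ denotes constants depending only on $\eps,L,\omega,\sigma$.

\head{Lemma (on contracting words).} {\em Let $w=g_n\cdots g_1$ be a word in $S$, let $x\in X$ and $y:=w(x)$. There is a set $Z\subset F$ with at most one point such that}

\noindent (a) $Dw(x)\ge C^{-1}e^{-\sigma n}d_{n,Z}(y)$;

\noindent (b) $w(B(x,\delta))\supset B\big(y,\,C^{-1}\delta e^{-2\sigma n}d_{n,Z}(y)\big)$ {\em for all $\delta\le r$.}

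\noindent{\em If $w$ is a shortest word sending $x$ to $y$, followed by identity letters, then $Z$ consists of accumulation points of the orbit of $x$.}

\pf Put $w_{i,j}:=g_j\cdots g_{i+1}$, $x_j:=w_{0,j}(x)$, $a_j:=\log Dw_{0,j}(x)$ and $b_j:=a_j+2\eps j$. Call $i$ a {\em Pliss time} if $b_j\le b_i$ for all $j\in[i,n]$. The last Pliss time is $n$. The first one, which we denote by $s$, maximizes $b$. If $i<i'$ are consecutive Pliss times, then $b_{i'}=\max_{j>i}b_j\ge b_{i+1}\ge b_i-L$.

If $i$ is a Pliss time, induction on $j\ge i$ and the choice of $r$ give
\begin{equation}\label{contr}
Dw_{i,j}\le e^{-\eps(j-i)}\quad\mbox{on }B(x_i,r).
\end{equation}
Since $\sum_{j<n}\omega(re^{-\eps j})\le C+\sigma n$, it follows that
\begin{equation}\label{dist}
C^{-1}e^{-\sigma n}\le Dw_{i,n}/e^{a_n-a_i}\le Ce^{\sigma n}\quad\mbox{on }B(x_i,r).
\end{equation}
For $j\le s$, we have $a_j-a_s\le2\eps(s-j)$. A descending induction then shows that the derivative of $w_{j,s}^{-1}$ is at most $e^{3\eps(s-j)}$ on $B(x_s,\delta e^{-3\eps s})$. So $w_{0,s}(B(x,\delta))$ contains this ball. Let
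$$\ell:=\exp(a_n-a_s-3\eps s).$$
By (\ref{dist}), $w(B(x,\delta))$ contains $B(y,C^{-1}\delta e^{-\sigma n}\ell)$. Also $\ell\ge e^{-Ln}$, and $\ell\le Dw(x)$ because $b_s\ge b_0=0$. It therefore suffices to find $Z$ with $\ell\ge C^{-1}e^{-\sigma n}d_{n,Z}(y)$.

By the pigeonhole principle, there is $K=K(\eps,r)$ such that any $K$ Pliss times include two, $i<i'$, with $\dist(x_i,x_{i'})\le r/4$ and $e^{-\eps(i'-i)}\le1/4$. If there are fewer than $K$ Pliss times, then $b_n\ge b_s-KL$. Hence $\ell\ge e^{-3\eps n-KL}$, and $Z=\emptyset$ works.

Otherwise, take $i<i'$ as above among the first $K$ Pliss times. By (\ref{contr}), $f:=w_{i,i'}$ maps $B(x_i,r)$ into $B(x_i,r/2)$ with derivative $\le1/4$. Its fixed point $z$ in this ball belongs to $F$. Since $w_{i,n}(z)\in S^{n-i}z$, inequality (\ref{dist}) gives
$$\dist(y,S^{n-i}z)\le Ce^{\sigma n}e^{a_n-a_i}.$$
On the other hand, $b_i\ge b_s-KL$ gives $\ell\ge e^{a_n-a_i}e^{-3\eps i-KL}$. Thus $Z=\{z\}$ works.

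Under the last hypothesis of the lemma, $x_i=x_{i'}$ would force all the letters of $f$ to be trivial, which is impossible. So $x_i\ne z$, and the points $f^k(x_i)$ accumulate on $z$.\eop

\noindent{\bf Proof of the Proposition.} We first count orbits. Let $z\in F$ and $Z:=\{z'\in F:z'\prec z\}$. For each $y\in S^nz$, apply (b) to a shortest word sending $z$ to $y$, completed to length $n$, with $\delta=r/4$. We find that $y$ is the only point of the orbit of $z$ in $B(y,\theta d_{n,Z}(y))$, where $\theta:=C^{-1}e^{-2\sigma n}\le1$. The balls of half these radii are therefore disjoint. On the one centred at $y$ we have $d_{n,Z}\le2d_{n,Z}(y)$, so the integral of $1/d_{n,Z}$ over it is at least $\theta/4$. Consequently,
\begin{equation}\label{orb}
|S^nz|\le Ce^{2\sigma n}\int_X\frac{dy}{d_{n,Z}(y)}.
\end{equation}
If $|S^nZ|\le Ce^{(3\eps+\tau)n}$ for all $n$, with $\tau\ge0$, then (\ref{int}) bounds this integral by $Ce^{(3\eps+\tau+\sigma)n}$. Chains for $\prec$ have at most $N$ elements, so induction along $\prec$ gives $|S^nF|\le Ce^{(3\eps+3N\sigma)n}$.

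Now let $g\in S^n$ and $y\in X$. Applying (a) to $w=g^{-1}$ and $x=g(y)$, we get $Dg(y)\le Ce^{\sigma n}/d_{n,F}(y)$. By (\ref{int}) again,
$$V_S^n(\Leb)\le Ce^{(3\eps+(3N+2)\sigma)n}.$$
Since $N$ does not depend on $\sigma$, we may take $\sigma:=\eps/(3N+2)$.\eop

Together with \S II, this proves (iv)$\Rightarrow$(iii).

\head{IV. On continuous actions of zero entropy.}
Here Lebesgue measure plays no role, and a tempered measure has to be built. We work inside a nonempty open interval $I$, and distinguish two cases according to the presence of slow points. Note that the set of slow points is invariant.

Fix systems $S_1\subset S_2\subset\cdots$ exhausting $\Gamma$, and let
$$\|m\|_k:=\sum_{n\ge0}e^{-n/k}\,V_{S_k}^n(m).$$
These quantities increase with $k$, and $m$ is tempered exactly when all of them are finite.

\head{Lemma (on splitting atoms).} {\em If the slow points are dense in $I$, then $I$ carries a tempered probability measure without atoms.}

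\pf Call a probability measure {\em elementary} if it is supported on finitely many slow points of $I$. Such a measure is tempered. We claim that, given an elementary $m$, an integer $k$ and $\eta>0$, we can spread each atom $y$ of $m$ over $(y,y+\eta)$ so as to obtain an elementary $m'$ with
$$\|m'\|_j\le\|m\|_j+\eta\qquad(j\le k).$$

The functionals $V_S^n$ are subadditive, and they are additive on measures carried by distinct orbits. So we may assume that $m=\sum_i\lambda_i\delta_{g_ix}$, where $x\in I$ and the points $g_ix$ are distinct. Let $S$ be a system containing $S_k$ and the $g_i$. Choose a slow point $x'$ just to the right of $x$, so that for $J:=(x,x']$ each $g_iJ$ lies in $I\cap(g_ix,g_ix+\eta)$. For $a>0$, let $\nu$ be the finite measure (\ref{nu}) built from $\delta_{x'}$ and $S$. Put
$$\nu_J:=\nu|_J/\nu(J),\qquad m'':=\sum_i\lambda_i\,(g_i)_*\nu_J.$$

Fix $j\le k$ and $n$. For a point $y$, consider the pairs $(g,i)$ with $g\in S_j^n$ and $gg_ix=y$. When there are any, let $\lambda(y)$ be the largest of the corresponding $\lambda_i$. Then $V_{S_j}^n(m)=\sum_y\lambda(y)$. The corresponding intervals $gg_iJ$ have the same left endpoint, so one of them, $J_y$, contains all the others. By (\ref{quasi}),
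$$\nu(J_y)\le e^{a(n+1)}\nu(J),\qquad g_*m''\le\frac{e^{a(n+1)}}{\nu(J)}\sum_y\lambda(y)\,\nu|_{J_y}\quad(g\in S_j^n).$$
Hence $V_{S_j}^n(m'')\le e^{2a(n+1)}V_{S_j}^n(m)$. By dominated convergence, $\|m''\|_j<\|m\|_j+\eta$ for all $j\le k$ if $a$ is small. Finally, replace $\nu_J$ by its normalized restriction to a finite set of almost full mass. This multiplies our bounds by a factor as close to $1$ as we wish, and proves the claim.

Start with a Dirac mass $m_1$ at a slow point of $I$, and define $m_{k+1}:=(m_k+m_k')/2$, using the claim with parameters $k$ and $\eta_k$. We require $\eta_k\le\eta_{k-1}/2$ and $\eta_k\le r_k/8$, where $r_k$ is the least distance between distinct points of $\mathrm{supp}(m_k)\cup\partial I$. The atoms of $m_k$ then have mass at most $2^{1-k}$. All later measures are obtained from $m_k$ by moving mass by at most $r_k/4$, so they give mass at most $2^{1-k}$ to every interval of length $r_k/4$. A weak limit is therefore carried by $I$ and has no atoms. For each $j$, the sequence $\|m_k\|_j$ is bounded, so the limit is tempered by lower semicontinuity.\eop

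\noindent{\bf Lemma (on intervals without slow points).} {\em Assume that $h(S)=0$ for all $S$. If $I$ contains no slow point, then it carries a nonzero tempered measure without atoms.}

\pf Suppose that the orbit of a point $x$ misses an interval of length $\delta>0$ adjacent to $x$. Two images of this interval are then disjoint whenever the corresponding images of $x$ are distinct. Hence $|S^nx|\le p_S(n,\delta)$, and $x$ is slow.

Let $U$ be the component of the open set $\Gamma I$ that contains $I$. It has no slow point. If a closed invariant set met $U$ without containing it, then one of its gaps would have an endpoint in $U$, and this endpoint would be slow. So the stabilizer of $U$ acts minimally on $U$.

Suppose that an element $g$ of the stabilizer has a fixed point in $U$ but is not the identity on $U$. Up to inverting $g$, it contracts some compact interval $J\subset U$ towards an endpoint $x$ of $J$. Choose $f$ with $f(x)$ interior to $J$. For large $k$, the intervals $g^k(J)$ and $fg^k(J)$ are disjoint and contained in $J$, which contradicts the vanishing of entropy.

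The group induced on $U$ thus acts freely and minimally. By H\"older's theorem (see \cite[\S2.2]{Na11}), such an action on the line or the circle is conjugate to one by translations. It therefore preserves a Radon measure on $U$ with full support and no atoms. This measure extends to a $\Gamma$-invariant measure $\tilde m$ on the disjoint union of the images of $U$.

Let $m$ be the restriction of $\tilde m$ to a nondegenerate compact interval $J\subset I$. Then $V_S^n(m)=\tilde m(S^nJ)$. A maximal disjoint family among the intervals $gJ$, $g\in S^n$, has at most $p_S(n,|J|)$ members. The intervals $gJ$ that meet a given member are covered by that member and the two which extend farthest on either side. Hence $V_S^n(m)\le3p_S(n,|J|)\,\tilde m(J)$, and $m$ is tempered.\eop

\noindent{\bf End of the proof of Theorem B.} Assume (i), or assume that the slow points are dense. Let $(I_k)$ be a countable basis of open intervals. Either the slow points are dense in $I_k$, or some subinterval of $I_k$ has none. In both cases, $I_k$ carries a nonzero tempered measure $m_k$ without atoms. Scale it so that $\|m_k\|_k\le2^{-k}$. Then $\sum m_k$ is tempered, has full support and has no atoms, so \S II gives (iii).

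The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) follow from \S I. Since (i) excludes resilient orbits, (iii) also implies (iv). The implication (iv)$\Rightarrow$(iii) was proved in \S III.\eop

\head{V. On the space of actions.}
To prove Theorem C, we first run the construction of \S II, with $m=\Leb$, for all $\rho\in\mathcal R$ at once. Fix $S$ and $\eps$. The measure $\nu_k$ has density
$$D_k(\rho)=\sum_{n\ge0}e^{-\eps_kn}\max_{g\in S_k^n}D\rho(g).$$
By the uniformity in the Proposition, this series converges in $L^1$ uniformly on compact subsets of $\mathcal R$. Since $\mathcal R$ is metrizable, $D_k:\mathcal R\to L^1$ is continuous. Condition (\ref{tol}) now reads
$$\big\|u_kD_{k+1}(\rho)-D_k(\rho)\big\|_{L^1}<2^{-k}.$$

For a fixed continuous $\varphi$, the function $\widehat\varphi\in C(X)$ of (\ref{hat}) depends continuously on $\rho$. So a choice of $\varphi$ that gives this inequality at one action also gives it at nearby ones. Both the inequality and the property of being $k$-moderate are convex in $u_k$. A partition of unity on $\mathcal R$ thus provides admissible functions $u_k\in C(X)$ that depend continuously on $\rho$.

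The convergence of the $\mu_k$ is uniform in $\rho$, and so is that of (\ref{series}). Hence $\mu=W\,\Leb$, where $W>0$ almost everywhere, and both $W\in L^1$ and $c(g)\in C(X)$ depend continuously on $\rho$. By (\ref{RN}),
\begin{equation}\label{cob}
c(g)=\log D\rho(g)+\log W\circ\rho(g)-\log W\qquad\mbox{almost everywhere.}
\end{equation}

\noindent{\bf End of the proof of Theorem C.} Choose systems $\Sigma_1\subset\Sigma_2\subset\cdots$ exhausting $\Gamma$. Let $W_k$ and $c_k$ be given by the above for $S=\Sigma_k$ and $\eps=1/k$. Put also $W_0:=1$ and $c_0(g):=\log D\rho(g)$. Following \cite[\S IV]{Na14}, we interpolate the logarithms of the densities. For $t=k+s$ with $s\in[0,1]$, let
$$W_t:=W_k^{1-s}W_{k+1}^s,\qquad c_t:=(1-s)c_k+s\,c_{k+1},\qquad\psi_{\rho,t}(x):=\frac{\int_0^xW_t}{\int_0^1W_t}.$$
Since $W_t\le W_k+W_{k+1}$, dominated convergence along subsequences shows that $W_t\in L^1$ is continuous in $(\rho,t)$. Hence so is the homeomorphism $\psi_{\rho,t}$. Relation (\ref{cob}) holds for $W_t$ and $c_t$. Therefore $\rho_t(g)$ is a $C^1$ diffeomorphism with derivative $e^{c_t(g)}\circ\psi_{\rho,t}^{-1}$, which is continuous in $(\rho,t)$.

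For $g\in\Sigma_k$ and $t\ge k$, we have $|\log D\rho_t(g)|\le1/k$, whatever $\rho$ is. On the interval, $\rho_t(g)$ thus tends to the identity, uniformly in $\rho$. On the circle, the displacement of a lift of $\rho_t(g)$ varies by at most $e^{1/k}-1$, and the translation number lies between its extreme values. So $\rho_t(g)$ tends, uniformly in $\rho$, to the rotation by the rotation number of $\rho(g)$. The map $\rho\mapsto\rho_\infty$ is then a continuous retraction of $\mathcal R$ onto the actions by translations, and it is homotopic to the identity.\eop

\head{VI. On pseudogroups.}
We now prove Theorem D. In (\ref{res}), one of $f,g$ has derivative $<1/2$ somewhere on $[x,y]$, and this persists under conjugacy. This gives one implication. For the other, assume that there is no resilient orbit and that $T\subset(0,1)$.

A system now consists of $id_T$ and a finite symmetric set of pieces. Words are applied wherever they are defined, and $g_*m$ is the image of the restriction of $m$ to the domain of $g$. With these conventions, (\ref{quasi}) and the formula for $V_S^n(\Leb)$ remain valid. The boundaries of the domains require one change in \S III and one in \S II.

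\vspace{0.15cm}
\noindent{\em Lebesgue measure is tempered.} For some $t_0>0$, each piece of $S$ extends within $\mathcal G$ to the closed $2t_0$-neighbourhood of its domain. Fix these extensions. For $0\le t\le t_0$, let $S(t)$ consist of $id_T$ and their restrictions to the closed $t$-neighbourhoods. Choose $L$ and $\omega$ for the extensions and their inverses. Take $r$ so small that, in addition, the extensions (resp.\ their inverses) are defined on the $r$-balls centred in the domains (resp.\ ranges) of the corresponding pieces of $S(t_0)$. Define $F$ and $\prec$ as in \S III, requiring $f\in\mathcal G$ to be defined on $B(z,r/2)$. The two ping-pong arguments are unchanged.

Let $t<t'\le t_0$, and let $w$ be a word in $S(t)$ defined at $x$. Words made only of identity letters may be ignored. The proof of the lemma on contracting words evaluates letters and their inverses only within distance $r$ of the points $x_j$. It therefore applies with the extended letters, except that $w_{i,n}(z)$ need not belong to $S(t)^{n-i}z$.

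However, (\ref{contr}) shows that $w_{i,j}(z)$ is within $t'-t$ of $x_j$ once $j-i\ge q$, where $q$ depends only on $\eps$, $r$ and $t'-t$. Hence $w_{i,n}(z)\in S(t')^{n-i}Z^*$, where $Z^*$ is the finite set of images of $Z$ under at most $q$ extended letters. So the lemma and (\ref{int}) hold with $S(t')^{n-i}Z^*$ in place of $S^{n-i}Z$.

We claim that for $z\in F$, every point $x$ of the $\mathcal G$-orbit of $z$ and every $t<t_0$, the growth rate of $|S(t)^nx|$ is at most $3\eps$. Indeed, $x$ is isolated in its orbit, so (\ref{orb}) holds for $|S(t)^nx|$, with $Z=\{z':z'\prec z\}$ and a constant depending on $x$. Choose $t'\in(t,t_0)$. By induction along $\prec$, the claim applies to $t'$ and the points of $Z^*$. As $\sigma$ is arbitrary, it follows for $x$. Part (a) of the lemma, with $t=0$, now gives $V_S^n(\Leb)=O(e^{4\eps n})$.

\vspace{0.15cm}
\noindent{\em The derivatives can be made continuous.} Choose systems $S=S_{-1}\subset S_0\subset S_1\subset\cdots$ with two properties. First, each piece of $S_{k-1}$ has a chosen extension in $S_k$ to a neighbourhood of its domain. Second, every germ of $\mathcal G$ is the germ of a piece of some $S_k$ at an interior point of its domain. Define $\nu_k$ and $q_k$ for $k\ge0$ as in \S II, with $m=\Leb$.

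For each piece $g\in S_k$, take a continuous function $\theta_g:T\to[0,1]$ supported in the interior of the domain of $g$, and equal to $1$ on the domains of the pieces of $S_{k-1}$ for which $g$ was chosen. Replace (\ref{hat}) by
$$\widehat\varphi:=\lim_{n\to\infty}P^n\varphi,\qquad P\varphi:=\max\Big\{\varphi,\ e^{-2\eps_k}\max_g\,\theta_g\cdot(\varphi\circ g)\Big\}.$$
The function $P^n\varphi$ is a maximum over words of length at most $n$, and a word of length $j$ contributes at most $e^{-2\eps_kj}$. The limit is thus uniform, and it is continuous if $\varphi$ is. We still have $\widehat q_k=q_k$ almost everywhere, and $\widehat\varphi\circ g\le e^{2\eps_k}\widehat\varphi$ on the domain of each $g\in S_{k-1}$.

The rest of \S II then applies word for word, with (\ref{series}) converging uniformly on the domain of each piece of each $S_k$. It gives a finite measure $\mu$ equivalent to $\Leb$ on $T$, and $x\mapsto\mu(T\cap(0,x))$ is the required conjugacy.\eop

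\head{VII. Some final comments.}
Theorems A and B might suggest that $e^{h(S)}$ is the best Lipschitz constant for every action by homeomorphisms. The following example disproves this, and completes the proof of Theorem A.

\head{Proposition (on a gap between entropy and Lipschitz constants).} {\em There is a group of bi-Lipschitz homeomorphisms of the interval, generated by a system $S$, such that $h(S)\le\log12$ while every conjugate satisfies $\max_{g\in S}\mathrm{Lip}(g)\ge24$.}

\pf Identify $X$ with $[-\infty,+\infty]$ by means of the arctangent. For $1\le j\le48$, let $v_j$ be the homeomorphism of $[0,1]$ that is affine on $[0,\frac14]$, $[\frac14,\frac34]$ and $[\frac34,1]$, and sends $[\frac14,\frac34)$ onto the $j$-th of its $48$ equal half-open parts. Its slopes lie between $1/48$ and $3$.

For $k\ge1$, cut $[k,k+1]$ into intervals of length $\delta_k:=2^{-k^2}$, called cells of type $0$. Their translates by $\delta_k/2$ that lie in $[k,k+1]$ are the cells of type $1$. The half-open middle halves of the cells of both types tile
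$$C_k:=[k+\delta_k/4,\ k+1-\delta_k/4).$$
Let $u_{e,j}$ act as a rescaled copy of $v_j$ on every cell of type $e$, and as the identity elsewhere. Let $S$ consist of the maps $g_{e,j}:=u_{e,j}+1$, their inverses and the identity. These maps are bi-Lipschitz on $\mathbb R$ with bounded displacement, hence bi-Lipschitz on $X$.

A $\lambda$-Lipschitz conjugate gives a probability measure $\mu$ of full support with $g_*\mu\le\lambda\mu$ for $g\in S$. For one of the two types $e$, the middle halves in $C_k$ carry at least half of $\mu(C_k)$. The $48$ images of their union under the maps $g_{e,j}$ are disjoint and lie in $C_{k+1}$. Hence $\mu(C_{k+1})\ge(24/\lambda)\,\mu(C_k)$ for all $k$, which forces $\lambda\ge24$.

To bound the entropy, fix $\delta>0$. There are $c>0$ and $k_0$ such that every interval of length $\ge\delta$ in $X$ contains an interval of Euclidean length $c$ lying in some $[k,k+1]$ with $|k|\le k_0$. Follow this interval along a word of length $n$. A step from $[k,k+1]$ up to $[k+1,k+2]$ multiplies its length by at least $1/48$, and a step back down multiplies it by at least $1/3$. In particular, the length always remains at least $c\,48^{-n}$. Either step is an isometry if $k\le0$, and changes the length by at most $2\delta_k$ if $k\ge1$.

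Choose $k_n=O(\sqrt n)$ so that $2\delta_k\le c\,48^{-n}/(2n)$ for $k\ge k_n$. The steps with $k\ge k_n$ multiply the length by at least $(1-\frac1{2n})^n\ge\frac12$ in total. For each $k$, there is at most one more upward step than there are downward steps. Since $48=12\cdot4$ and $3=12/4$, the steps with $1\le k<k_n$ contribute a factor of at least $12^{-n}4^{-k_n}$.

Every interval counted by $p_S(n,\delta)$ thus contains an interval of Euclidean length at least $\frac c2\,12^{-n}4^{-k_n}$ lying in $[-k_0-n,\,k_0+n+1]$. This gives $h(S)\le\log12$.\eop

\noindent{\bf Remark.} The class $C^1$ in Theorem B cannot be improved to $C^{1+\alpha}$. Indeed, there are groups of intermediate growth acting faithfully on the interval, and none of them does so by $C^{1+\alpha}$ diffeomorphisms \cite{Na08}. Nor can smoothability be dropped from (iv), since there are Lipschitz actions of positive entropy without resilient orbits \cite{GLW}. Two problems raised in \cite{Na14} are not settled here: the local path-connectedness of the space of actions, and its connectedness for $BS(1,2)$, which has actions with resilient orbits.

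\end{document}
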